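\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Theorem}[Proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{Definition}[Proposition]{Definition}
\newtheorem{Note}[Proposition]{Note}
\def\CC{\mathbb{C}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\Re{\mathrm{Re\,}}
\def\PI{P$_{\rm I}$}
\def\Sr{S_{\rm reg}}
\def\Si{S_{\rm irr}}
\DeclareMathOperator{\diag}{diag}

\title[First integrals of minimal growth]{First integrals of minimal growth of the Painlev\'e equation \PI\ and the growth of the Riemann--Hilbert map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the monodromy data of \PI\ are determined by the nonlinear equation itself. Its entire first integrals of least possible growth are exactly the polynomials in the five Stokes multipliers, and each multiplier is singled out by one family of tronqu\'ee solutions. This is a case of a general theorem on linear equations of any order, on any compact Riemann surface, with apparent, regular and generic (possibly ramified) irregular singularities. We find the logarithmic size of their monodromy data in terms of the coefficients, up to a constant factor which is uniform on the whole moduli space. It follows that the regular functions on the corresponding character varieties are the holomorphic functions of exponential type. As an application, for every smooth projective variety and every rank, we recover the algebraic structure of the Betti moduli space from Simpson's compactification of the de Rham moduli space.
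\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Painlev\'e equation \PI\ and its first integrals}\label{intro}

All solutions of
\begin{equation}\label{p1}
y''=6y^2+z
\end{equation}
are meromorphic in $\CC$, with double poles. Along each of them the Stokes multipliers of
\begin{equation}\label{lax}
\psi_{\lambda\lambda}-\frac{\psi_\lambda}{\lambda-y}=\Big(4\lambda^3+2z\lambda+2H-\frac{y'}{\lambda-y}\Big)\psi,
\qquad H=\tfrac12y'^2-2y^3-zy,
\end{equation}
are constant. We use the normalization of \cite{Kapaev}, where \eqref{lax} is the equation for the second row of the $\Psi$-function. The multipliers $s_k$, $k\in\ZZ_5$, are entire functions of $(z,y,y')$. They give a bijection between the solutions of \eqref{p1} and the points of the affine surface
\begin{equation}\label{surf}
\mathcal S=\{s\in\CC^5:\ 1+s_ks_{k+1}=-is_{k+3},\ k\in\ZZ_5\},
\end{equation}
see \cite{KK,FIKN}. The five families $\mathcal T_k$ of tronqu\'ee solutions correspond to the five lines $s_k=0$ \cite{Kapaev,CCH}. The connection formulae of \PI\ are the relations \eqref{surf}, written in terms of asymptotic parameters.

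Costin, Costin and Huang \cite{CCH} ask whether such formulae come from the Painlev\'e property alone, or depend on an additional structure such as \eqref{lax}. In \cite{CCH,CCH2} they compute the Stokes constant of the tronqu\'ees without using \eqref{lax}.

We address the structural side of this question. As a complex manifold, $\mathcal S$ is just the set of solutions of \eqref{p1}, and any entire function of the $s_k$ is again a first integral. What \eqref{lax} appears to add is a distinguished finitely generated algebra of first integrals, in which the connection problem is algebraic. We prove that this algebra is defined by \eqref{p1} alone, through a growth condition.

The same problem arises for every isomonodromic system, and in nonabelian Hodge theory. The Riemann--Hilbert map from linear differential equations to monodromy data is holomorphic but transcendental, and one wants to recognize the algebraic functions of the monodromy on the side of the equations. We solve the problem in this form, by finding the exact rate of growth of the map.

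\section{Main results}

\subsection{Overview}
Theorem \ref{thP1} describes the first integrals of minimal growth of \PI. It is deduced from the main result, Theorem \ref{main}, a two-sided estimate for the monodromy of a linear equation. Theorem \ref{regular} characterizes the algebraic functions of monodromy data in general. It covers the linear problems of the six Painlev\'e equations and the systems of Jimbo, Miwa and Ueno \cite{JMU}. In \S\ref{hodge} we treat flat connections on projective varieties.

The essential point is the \emph{lower} bound: large coefficients force large monodromy, whatever cancellations occur. To our knowledge the most general earlier result of this kind is that of Dumas \cite{Dumas}, for second order equations without singularities on a compact surface. The WKB method gives finer information, but only under nondegeneracy assumptions or in special families. Our lower bound rests instead on a doubling inequality, Proposition \ref{doubling}. Earlier work and the origin of the tools are discussed in \S\ref{refs}.

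The results have two limitations. We prove that the algebra generated by the $s_k$ is independent of \eqref{lax}, but the proof uses \eqref{lax}; it is not a derivation of \eqref{surf} without a linear problem. Also, irregular singularities whose leading exponents coincide are not treated.

\subsection{First integrals of minimal growth}
By a \emph{first integral} of \eqref{p1} we mean an entire function $F(z,y,y')$ on $\CC^3$ which is constant along solutions. Put
$$\|(z,y,y')\|=1+|z|^{1/4}+|y|^{1/2}+|y'|^{1/3}.$$
With these weights the action $\oint y'\,dy$, which is the adiabatic invariant of \cite{CCH}, has weight $5$. Let $\mathcal A$ be the algebra of first integrals such that $\log|F|\le C_F\|(z,y,y')\|^5$ for some constant $C_F$.

\begin{Theorem}[The monodromy data are intrinsic]\label{thP1}\

(i) $\mathcal A$ consists exactly of the polynomials in $s_0,\dots,s_4$. Thus $\operatorname{Spec}\mathcal A=\mathcal S$.

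(ii) A first integral with $\log^+|F|=o(\|(z,y,y')\|^5)$ is constant.

(iii) The elements of $\mathcal A$ which vanish on no solution outside $\mathcal T_k$ are the functions $cs_k^j$, with $c\ne0$ and $j\ge0$.

(iv) Let $V=H+\dfrac{y'\bar y}{2(1+|y|^2)}$. Uniformly in $(z,y,y')\in\CC^3$,
$$|z|^{5/4}+\log\Big(2+\sum_k|s_k|\Big)\ \asymp\ 1+|z|^{5/4}+|V|^{5/6}.$$
\end{Theorem}

Here $A\asymp B$ means $A\lesssim B\lesssim A$, and $A\lesssim B$ means $A\le CB$. The theorem is proved in \S\ref{pfP1}.

\begin{Note}
By (i) and (iii), equation \eqref{p1} and its tronqu\'ees determine each $s_k$ up to a constant factor. The relations \eqref{surf} fix these factors.
\end{Note}

\subsection{The size of the monodromy of a linear equation}\label{setting}

{\bf Notations.} Fix positive integers $n,m$, a compact connected Riemann surface $X$, a nonempty finite set $S=\Sr\sqcup\Si\subset X$, and a meromorphic vector field $\partial$ with no zeros or poles outside $S$. For each $p\in S$ fix a meromorphic function $\xi$ on $X$ which is a coordinate on a disc $|\xi|<4$ centered at $p$. These discs are taken disjoint, and $\theta=\xi\,d/d\xi$. For each $p\in\Si$ fix an integer $d\ge1$, a positive $\kappa\in d^{-1}\ZZ$, and \emph{distinct} numbers $c_1,\dots,c_n\in\CC$. Put
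$$x=\xi^{-\kappa},\qquad \delta=1/(d\kappa)\le1 .$$
Unless stated otherwise, the positive constants $C,c$ and those implied in $O$, $\lesssim$, $\asymp$ depend only on the fixed data, and not on the equation.

\begin{Definition}
An equation with coefficients meromorphic on $X$,
\begin{equation}\label{ode}
\partial^n\psi+a_1\partial^{n-1}\psi+\dots+a_n\psi=0,
\end{equation}
is \emph{admissible} if the following hold.

(a) Its solutions continue holomorphically along every path in $X\setminus S$.

(b) At $p\in\Sr$, the function $\xi^m\psi$ is bounded in sectors, for every solution $\psi$.

(c) At $p\in\Si$ there is a basis of formal solutions $\tilde\psi_i\in e^{q_i}\xi^{\alpha_i}\CC[[\xi^{1/d}]]$, where
$$|\alpha_i|\le m,\qquad q_i=c_i\xi^{-\kappa}+\sum_{0<\nu<\kappa,\ d\nu\in\ZZ}c_{i\nu}\xi^{-\nu}.$$
We put $T=\max|c_{i\nu}|^{\kappa/(\kappa-\nu)}$, the maximum over all $p,i,\nu$, and $T=0$ if there are no such terms.
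\end{Definition}

The poles of the $a_j$ outside $S$ are apparent singularities. Their positions are unrestricted: they may collide with each other or approach $S$.

\medskip
{\bf Monodromy data.} Let $p\in\Si$. Call $\phi\in\RR$ \emph{nonsingular} if $(c_i-c_j)e^{i\phi}\notin\RR$ for all $i\neq j$. For such $\phi$ there is a unique basis of solutions asymptotic to $(\tilde\psi_i)$ in a sector slightly larger than $|\arg x-\phi|\le\pi/2$, and it is locally constant in $\phi$ \cite{BJL}. Fix nonsingular directions $\phi_0<\dots<\phi_{l_*}=\phi_0+2\pi d\kappa$, with gaps less than $\pi/2$. Denote the corresponding bases, written as columns, by $\psi^l$.

From now on $\psi$ also denotes the column formed by a basis of solutions at a base point. Let $M_\gamma$ be its monodromy matrices along a fixed finite set of generators of $\pi_1(X\setminus S)$. Define $\Gamma_{l}=\Gamma_{p,l}$ by $\psi^l=\Gamma_l\psi$, the continuation being along a fixed path. The choice of $\psi$ and of constant factors in the $\tilde\psi_i$ gives a linear action of $GL_n\times(\CC^*)^{n|\Si|}$ on the tuples $(M_\gamma^{\pm1},\Gamma_{p,l}^{\pm1})$. Let $\mathbf f=(f_1,f_2,\dots)$ be a finite set of homogeneous generators of the invariant polynomials. These are the coordinates on the (wild) character variety. The \emph{size of the monodromy} is
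$$L=\log(2+|\mathbf f|).$$

{\bf Coefficients.} We measure meromorphic functions by geometric means,
$$|a|_X=\exp\int_X\log|a|,\qquad |b|_r=\exp\frac1{2\pi}\int_0^{2\pi}\log|b(re^{i\phi})|\,d\phi .$$
The first integral uses a fixed smooth area form of mass one, and the second uses the coordinate $\xi$. Near $p\in\Si$ write \eqref{ode} as
$$\theta^n\psi+b_1\theta^{n-1}\psi+\dots+b_n\psi=0 .$$
Then $x^{-j}b_j\to\beta_j$ as $\xi\to0$, where $\prod_i(\zeta+\kappa c_i)=\zeta^n+\beta_1\zeta^{n-1}+\dots+\beta_n$. Let $t\ge1$ be the least number such that, for all $j$, all $p\in\Si$ and all $0<r\le1$,
\begin{equation}\label{deft}
|a_j|_X\le t^j,\qquad |b_j-\beta_jx^j|_r\le t^\delta(t+r^{-\kappa})^{j-\delta}.
\end{equation}
Put
$$\omega_p(r)=\min_{|\xi|=r}\ \max\{|\Re\zeta|:\ \zeta^n+b_1(\xi)\zeta^{n-1}+\dots+b_n(\xi)=0\},$$
where the minimum is read as an infimum if the circle contains poles. The \emph{size of the equation} is
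\begin{equation}\label{defN}
N=t+\sum_{p\in\Si}\int_{t^{-1/\kappa}}^1\omega_p(r)\,\frac{dr}r .
\end{equation}
It is computed from the coefficients, without solving the equation.

\begin{Theorem}[Growth of the Riemann--Hilbert map]\label{main}
For all admissible equations,
$$L\ \lesssim\ N\ \lesssim\ L+T .$$
In particular $L\asymp N$ when the $q_i$ are fixed. If there are no irregular points, then
$$L\asymp1+\max_j|a_j|_X^{1/j}.$$
\end{Theorem}

The proof occupies \S\S\ref{prelim}--\ref{lower}.

\begin{Note}
Always $t\le N\lesssim t\log 2t$, and the integral in \eqref{defN} cannot be dropped. For the Mathieu equation $(\lambda\frac d{d\lambda})^2\psi=(\lambda+\lambda^{-1}+a^2)\psi$ we have $t\asymp1+|a|$, while $N\asymp 1+|a|+|\Re a|\log(2+|a|)$.
\end{Note}

\subsection{Algebraic functions of the monodromy data}

A holomorphic function of polynomial growth on a closed algebraic subvariety of an affine space is the restriction of a polynomial \cite{Bjork}. Theorem \ref{main} therefore gives the following at once.

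\begin{Theorem}\label{regular}
Let $\mathcal E$ be a family of admissible equations with $T$ bounded, whose monodromy data $\mathbf f$ form a dense subset (in the usual topology) of a closed algebraic variety $\mathcal M$. A holomorphic function $F$ on $\mathcal M$ is a polynomial in $\mathbf f$ if and only if $\log|F(\mathbf f)|\le C_FN$ on $\mathcal E$, for some constant $C_F$.
\end{Theorem}

\begin{Note}
Consider a rational system $\Psi_\lambda=A(\lambda)\Psi$ as in \cite{JMU}, or any trace-free $2\times2$ rational system, with fixed poles and formal exponents. Choose a row $u$ of polynomials of degree less than $n$ such that the entries of $u\Psi$ are linearly independent. These entries satisfy an admissible equation with the same monodromy data. Holomorphic functions of these data are first integrals of the isomonodromic flow, and Theorem \ref{regular} tells which of them are algebraic. By Theorem \ref{main}, a change of $u$ changes $N$ only by a bounded factor.
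\end{Note}

\section{Application: recovering the Betti algebraic structure}\label{hodge}

Let $Y$ be a smooth connected complex projective variety. Let $M_B$ be the variety of characters of representations $\pi_1(Y)\to GL_n(\CC)$, and $M_{DR}$ the moduli space of flat connections of rank $n$, both with their reduced structure. They are isomorphic as analytic spaces, but in general not as varieties \cite{Si94}.

We use the following facts from \cite[\S\S4, 10, 11]{Si97}. The moduli space $M_{Hod}$ of semistable flat $\hbar$-connections with vanishing rational Chern classes is a good quotient of a scheme $R_{Hod}$ which carries a universal bundle with $\hbar$-connection. Its fiber at $\hbar=1$ is $M_{DR}$, its fiber at $\hbar=0$ consists of Higgs bundles, and $\CC^*$ acts by scaling. If $\mathcal U\subset M_{Hod}$ is the complement of the nilpotent Higgs bundles, then the geometric quotient $\mathcal U/\CC^*$ is a compactification of $M_{DR}$.

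Hence some compact set $\mathcal K\subset\mathcal U$ meets every orbit in $\mathcal U$. For $\nabla\in M_{DR}$ choose $\hbar\ne0$ with $\hbar\nabla\in\mathcal K$, and put $\|\nabla\|=1+|\hbar|^{-1}$. This is the size of a function with a simple pole along the divisor at infinity, in the orbifold sense. Let $L(\nabla)=\log(2+|\mathbf f|)$, where $\mathbf f$ now generates the coordinate ring of $M_B$.

\begin{Theorem}\label{betti}
We have $L(\nabla)\asymp\|\nabla\|$ on $M_{DR}$. The coordinate ring of $M_B$ is the ring of holomorphic functions on $M_{DR}$ such that $\log|F(\nabla)|\le C_F\|\nabla\|$ for some $C_F$.
\end{Theorem}

\begin{proof}
The second statement follows from the first and \cite{Bjork}. The set $\mathcal K$ is the image of a compact subset of $R_{Hod}$; this follows from \eqref{KN} below, applied in affine charts. On that subset the matrices of $\nabla$ in local frames of the universal bundle are $O(1/|\hbar|)$. Gronwall's inequality gives $L\lesssim\|\nabla\|$.

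If the reverse inequality fails, there is a sequence $(E_k,\hbar_k\nabla_k)$ with $\hbar_kL(\nabla_k)\to0$, converging in $R_{Hod}$ to a Higgs bundle $(E,\Phi)$ which is not nilpotent. Restrict everything to a smooth projective curve $X\subset Y$ on which $\Phi$ is not nilpotent, and choose $\partial$ and $S=\Sr$. For large $m$ the bundle $E^*(mS)$ is globally generated and has $H^1=0$. So it has a section $u$ with $u\,\Phi(\partial)^n\not\equiv0$, and $u$ is a limit of sections $u_k$ of $E_k^*(mS)$.

The pairings of $u_k$ with flat sections of $E_k$ span a monodromy invariant space of functions. We may assume that its dimension $\nu\le n$ is independent of $k$. It is the solution space of an admissible equation of order $\nu$, whose monodromy is a quotient of that of $\nabla_k|_X$. By Theorem \ref{main}, the coefficients satisfy $|a_j|_X\lesssim L(\nabla_k)^j$. They have bounded degree (\S\ref{prelim}). By Lemma \ref{degree}, along a subsequence, $\hbar_k^ja_j\to0$ outside a finite set. In terms of the dual connection the equation reads
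$$(\hbar_k\nabla^*_{k,\partial})^\nu u_k=-\sum_{j=1}^\nu\hbar_k^ja_j\,(\hbar_k\nabla^*_{k,\partial})^{\nu-j}u_k .$$
In the limit $u\,\Phi(\partial)^\nu\equiv0$, a contradiction.
\end{proof}

\begin{Note}
Thus the analytic space $M_{Hod}\to\CC$ with its $\CC^*$-action, which is the nonabelian Hodge filtration, determines $M_B$ as an algebraic variety. Moreover, every equivariant holomorphic map $M_{Hod}\to M'_{Hod}$ over $\CC$ induces an algebraic map $M_B\to M_B'$. Indeed, the image of $\mathcal K$ is compact, so the Gronwall bound gives $L'\lesssim\|\nabla\|\lesssim L$.
\end{Note}

\section{Proofs}

Three general lemmas used below are proved in \S\S\ref{appA}--\ref{appB}.

\subsection{Preliminaries}\label{prelim}

Let $W$ be the Wronskian of $\psi$. The form $dW/W$ is meromorphic on $X$. At $p\in S$, $W$ is $e^{\sum q_i}\xi^{\rho_p}$ times a unit, with $\Re\rho_p\ge-C$; here $q_i=0$ at regular points. By the residue theorem, the $\Re\rho_p$ and the number of zeros of $W$ in $X\setminus S$ are bounded. Up to sign, $a_jW$ is a minor of $(\psi,\partial\psi,\dots,\partial^n\psi)$. So it is holomorphic outside $S$, and at $p$ it grows no faster than $|\xi|^{-C}|e^{\sum q_i}|$. Hence the $a_j$ and the $b_j$ have bounded degree. So do the functions $b_j-\beta_jx^j$, since $\beta_j=0$ unless $j\kappa\in\ZZ$.

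Call \emph{special} the zeros and poles of those among these functions which are not identically zero. Their number is bounded. Give $X\setminus S$ a metric equal to $|d\xi/\xi|$ for $|\xi|\le3$. ``Away from the special points'' means at a distance at least a fixed small constant. Let $X_0$ be the complement of the discs $|\xi|<1$. By Lemma \ref{degree}, away from the special points the geometric means in \eqref{deft} are comparable to the pointwise values, on $X_0$ and on $|\xi|=r$ respectively.

The bases $\psi^l$ and $\psi^{l+1}$ have the same asymptotics on a neighborhood of the sector
$$\Sigma_l=\{\phi_l\le\arg x\le\phi_{l+1}\}.$$
Therefore the Stokes matrix $\Gamma_{l+1}\Gamma_l^{-1}$ and its inverse have unit diagonal, and an off-diagonal entry $(i,j)$ vanishes unless
\begin{equation}\label{stokes}
\Re\big((c_j-c_i)x\big)\le-c|x|\quad\text{on }\Sigma_l .
\end{equation}

Finally, for a linear action of a reductive group with homogeneous generating invariants $f_i$,
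\begin{equation}\label{KN}
\inf_g|g\cdot v|\lesssim\max_i|f_i(v)|^{1/\deg f_i}.
\end{equation}
Indeed, the vectors of least norm in their orbit closures form a closed cone on which the $f_i$ have no common zero except $0$ \cite{KN}. Then \eqref{KN} follows by homogeneity.

\subsection{The annuli around an irregular point}\label{necks}

Let $p\in\Si$ and $s=\log|\xi|$. The special points cut the interval $-\kappa^{-1}\log t\le s\le0$ into a bounded number of intervals $J$. Let $D(s)$ be the distance from $s\in J$ to the ends of $J$.

By \eqref{deft}, $|b_j|_r\lesssim t^j$ on these intervals. By Lemma \ref{degree}, on each $J$ we have $b_j=b\,\xi^k(1+O(e^{-D}))$ where $D\ge1$, and $|b_j|_r=|b|r^k$, for a constant $b$ and an integer $k$. If $k\ne0$ this forces $|b|r^k\lesssim t^je^{-D}$. In all cases
$$b_j=b_j^J+O(t^je^{-D})\quad\text{where }D\ge1,$$
with constants $b^J_j=O(t^j)$. Consequently, for each solution, the vector $Y=(t^{-j}\theta^j\psi)_{0\le j<n}$ satisfies, after a constant unitary change of basis,
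\begin{equation}\label{frozen}
\theta Y=\big(B_J+O(te^{-D})\big)Y\quad\text{where }D\ge1 .
\end{equation}
Here $B_J$ is constant, upper triangular and of norm $O(t)$. Let $B_J^0$ be its diagonal part and $\omega_J=\|\Re B^0_J\|$.

The roots of a monic polynomial of degree $n$ are locally H\"older of exponent $1/n$ in the coefficients. So $\omega_p=\omega_J+O(te^{-D/n})$ where $D\ge1$. Every circle contains a point away from the special points, so $\omega_p\lesssim t$ on all of $J$. Hence
\begin{equation}\label{Nsum}
N\asymp t+\sum_{p,J}\omega_J|J| .
\end{equation}
Put $E_\epsilon=\diag(1,\epsilon,\dots,\epsilon^{n-1})$. For $e^{-D/n}\le\epsilon\le1$ we have
\begin{equation}\label{shear}
E_\epsilon^{-1}\big(B_J+O(te^{-D})\big)E_\epsilon=B_J^0+O(t\epsilon).
\end{equation}

\subsection{Proof of the inequality $L\lesssim N$}\label{upper}

Away from the special points, $a_j=O(t^j)$ on $X_0$ and $b_j=O(t^j)$ for $|x|\lesssim t$. There the vectors $(t^{-j}\partial^j\psi)_j$ and $Y$, respectively, satisfy systems with matrices $O(t)$. Along a path of bounded length, the transition matrix and its inverse are then at most $e^{Ct}$ in norm. By (a), the base point and the paths can be moved away from the special points without changing $\mathbf f$. Choose the basis $\psi$ so that the matrix $(t^{-j}\partial^j\psi)_j$ is the identity at the base point. Then $\|M_\gamma^{\pm1}\|\le e^{Ct}$.

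Along a radius of the annulus $\{s\in J,\ D\ge1\}$ use \eqref{shear} with $\epsilon=e^{-D(s)/n}$. The derivative of $E_\epsilon$ contributes $O(1)$. So the transition matrix and its inverse have norm at most $\exp(\omega_J|J|+C(t+|J|))$, and $|J|\lesssim t$. These radii can be joined by paths of bounded length away from the special points. By \eqref{Nsum}, for each fixed $K$,
\begin{equation}\label{reach}
\big\|\big((x^{-j}\theta^j\psi)_{0\le j<n}\big)^{\pm1}\big\|\le e^{C_KN}
\end{equation}
at the points with $|x|=Kt$ and bounded argument which are away from the special points.

For $|x|\ge Kt$ and away from the special points, \eqref{deft} gives $x^{-j}b_j=\beta_j+O(K^{-\delta})$. Since $\theta=-\kappa x\,d/dx$, a fixed change of basis turns the vector $(x^{-j}\theta^j\psi)_j$ of a solution into a vector $Z$ with
$$dZ/dx=\big(\diag(c_1,\dots,c_n)+O(K^{-\delta})\big)Z .$$
Consider the line $x=e^{i\phi}(Kt+i\sigma)$, $\sigma\in\RR$. The values of $\phi$ near $\phi_l$ for which it passes within distance $\eta$ of a special point have measure $O(\sqrt\eta)$, uniformly in $K$. Choose $\phi$ close to $\phi_l$ so that the line is away from the special points. The numbers $\gamma_j=\Re(ie^{i\phi}c_j)$ are separated by a fixed constant.

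Fix an index $k$ and a small $\epsilon>0$. Write $Z=(Z^+,Z^0)$, where $Z^+$ contains the components with $\gamma_j>\gamma_k$. If $K$ is large, the cone $|Z^+|\ge\epsilon|Z^0|$ is invariant for increasing $\sigma$, and nonzero solutions in it grow at least like $e^{(\gamma_k+c)\sigma}$. The vector $Z$ of the solution $\psi_k^l$ is bounded by $e^{\gamma_k\sigma+o(|\sigma|)}$, so it never enters the cone. The same argument for decreasing $\sigma$ controls the components with $\gamma_j<\gamma_k$. Thus this vector makes an angle $O(\epsilon)$ with the $k$th axis.

At $\sigma=0$, the matrix of the vectors $Z$ of the basis $\psi^l$ is therefore close to the identity, up to a scaling of its columns. With \eqref{reach} we get $\Gamma_l=D_l\Gamma_l'$, where $D_l$ is diagonal and $\|(\Gamma_l')^{\pm1}\|\le e^{CN}$. Since $\Gamma_{l+1}\Gamma_l^{-1}$ and its inverse have unit diagonal, $\|(D_{l+1}D_l^{-1})^{\pm1}\|\le e^{CN}$. Normalize the formal solutions so that $D_0=I$. Then all $\Gamma_l^{\pm1}$ have norm at most $e^{CN}$, and $L\lesssim N$. \hfill$\Box$

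\subsection{Local holomorphic frames}\label{frames}

Put $\Lambda=L+T\ge\log2$. By \eqref{KN} we can, and from now on do, choose $\psi$ and the $\tilde\psi_i$ so that
$$\|M_\gamma^{\pm1}\|,\ \|\Gamma_{p,l}^{\pm1}\|\le e^{C\Lambda}.$$

A \emph{section} is a fixed linear combination $v$ of products $\partial^{i_1}\psi\otimes\dots\otimes\partial^{i_k}\psi$, with values in $(\CC^n)^{\otimes k}$. We regard exterior products as antisymmetric tensors, so derivatives and exterior products of sections are sections. Only finitely many sections, and finitely many branches of each, will occur. A change of branch changes $|v|$ by a factor at most $e^{C\Lambda}$.

For $K\ge4$ let $r_K=(K\Lambda)^{-1/\kappa}$ at the irregular points and $r_K=1/K$ at the regular ones. Let $X_K$ be the complement of the discs $|\xi|<r_K$. At an irregular point put
$$v^l=\big(\diag(e^{-q_i}\xi^{-\alpha_i})\,\Gamma_l\big)^{\otimes k}v .$$
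For $|x|\ge T$ the lower order terms of $q_i$ are $O(T^\delta|x|^{1-\delta})$. In particular, for fixed $K$, the norms $|v^l|$ and $|v|$ agree up to a factor $e^{C_K\Lambda}$ where $|\xi|\asymp r_K$.

\begin{Lemma}\label{frame}
There are constants $K_0$ and $m'$, with $r_{K_0}\le\frac14$, such that the following hold.

(i) Let $p\in S$, and let $M$ be the monodromy around $p$, acting on $(\CC^n)^{\otimes k}$. There is a matrix $R=(2\pi i)^{-1}\log M$ whose eigenvalues have bounded real parts, such that $\|\xi^{\pm R}\|\le e^{C\Lambda}$ for bounded $\arg\xi$ and $|\log|\xi||\lesssim\Lambda$. The function $v^\flat=\xi^{-R}v$ is single-valued. If $p\in\Sr$, then $\xi^{m'}v^\flat$ is holomorphic at $p$.

(ii) Let $p\in\Si$, $K\ge K_0$ and $\tau=(\xi/r_K)^{1/d}$. There is a vector function $G_K(\tau)$, holomorphic in the unit disc and continuous on its closure, such that
\begin{equation}\label{GK}
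|G_K-\tau^{m'}v^l|\le e^{-cK\Lambda}|G_K|\le\tfrac12|G_K|\quad\text{on }\Sigma_l,\ \ 0\le l<l_* .
\end{equation}

(iii) Put $\|v\|=\sup_{X_{K_0}}|v|$. Then $\sup_{X_K}|v|\le e^{C_K\Lambda}\|v\|$ for every $K\ge K_0$.
\end{Lemma}

\begin{proof}
(i) Cut the plane along a ray whose angle with every eigenvalue of $M$ is at least a fixed constant. Use a branch of the logarithm with bounded imaginary part. Define $R$ and $\xi^{\pm R}$ by Cauchy's formula, on a contour in the cut plane which lies in $e^{-C\Lambda}\le|\sigma|\le e^{C\Lambda}$ and at distance at least $e^{-C\Lambda}$ from the spectrum. By Cramer's rule, $\|(\sigma-M)^{-1}\|\le e^{C\Lambda}$ on this contour. The scalar factors $\exp(\pm\log\sigma\log\xi/2\pi i)$ obey the same bound. The last assertion follows from (b).

(ii) By \eqref{stokes}, if $K_0$ is large then $v^{l+1}=(I+A_l)v^l$, with $A_l$ holomorphic and $\|A_l\|\le e^{-c|x|}$ on $\Sigma_l\cap\{|x|\ge K_0\Lambda\}$. Let $\chi_l(\arg x)$ be a smooth function with values in $[0,1]$, equal to $0$ near $\phi_l$ and to $1$ near $\phi_{l+1}$. Put $\hat v=(I+\chi_lA_l)v^l$ on $\Sigma_l$. By uniqueness of the bases $\psi^l$, the functions $v^{l_*}$ and $v^0$ coincide as functions of $\tau$. So $\hat v$ is smooth and single-valued for $0<|\tau|\le1$. It satisfies $\partial_{\bar\tau}\hat v=\mu\hat v$, where
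$$\|\mu\|\lesssim|\tau|^{-1}\exp(-cK\Lambda|\tau|^{-d\kappa}).$$
Thus $\sup\|\mu\|\le e^{-cK\Lambda}$, with a smaller $c$. The Cauchy transform is bounded on $L^\infty$ of the disc. By contraction, $\partial_{\bar\tau}P=-P\mu$ has a continuous matrix solution with $\|P-I\|\lesssim e^{-cK\Lambda}$. Then $P\hat v$ is holomorphic in the punctured disc, and by (c) it has a pole of bounded order. Take $G_K=\tau^{m'}P\hat v$.

(iii) Apply the maximum principle to $\xi^{m'}v^\flat$ and to $G_{K_0}$.
\end{proof}

By Hadamard's three circles theorem, the ratio of the maxima of $|G_{K_0}|$ on $|\tau|\le\rho$ and on $|\tau|\le\rho/2$ is nondecreasing in $\rho$. By \eqref{GK}, as functions of $\xi$, $|G_K|$ and $|G_{K_0}|$ are proportional up to a bounded factor. Hence, uniformly in $K\ge K_0$,
\begin{equation}\label{hadamard}
\frac{\max_{|\tau|\le1}|G_K|}{\max_{|\tau|\le1/2}|G_K|}\ \lesssim\ \frac{\max_{|\tau|\le1}|G_{K_0}|}{\max_{|\tau|\le1/2}|G_{K_0}|}.
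\end{equation}

\subsection{The doubling inequality}

\begin{Proposition}\label{doubling}
Fix $K\ge K_0$ and a small $\varrho>0$. There is a constant $C$ such that, for every disc $B$ of radius $\varrho$ centered in $X_K$,
$$\sup_B|v|\ge e^{-C\Lambda}\|v\| .$$
\end{Proposition}

If $\Si=\emptyset$ this follows at once from Lemmas \ref{frame}(iii) and \ref{cartan}. In general $X_K$ contains cylinders of length about $\log\Lambda$, and we must exclude that $\log|v|$ decreases by an amount of order $\Lambda$ per unit length along them. We reduce to a section of almost constant direction, and apply the argument principle to it.

\subsubsection{Reduction}
Suppose the proposition fails. Then there is a sequence of equations and discs such that, after multiplying $v$ by a constant, $\|v\|=1$ and $\Lambda^{-1}\log\sup_B|v|\to-\infty$. In this proof constants may depend on the sequence, but not on its index. A quantity is \emph{moderate} if its norm is at most $e^{C\Lambda}$ for some $C$, and \emph{appreciable} if its norm is at least $e^{-C\Lambda}$ for some $C$. It is \emph{negligible} if its norm is eventually less than $e^{-C\Lambda}$ for every $C$. Along a suitable subsequence, any given quantity is either appreciable or negligible.

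Let $w_0=1$ and $w_j=v\wedge\partial v\wedge\dots\wedge\partial^{j-1}v$. By Lemma \ref{frame}(iii) and Cauchy's estimates, each $\|w_j\|$ is moderate. Also $\|w_1\|=1$, and $w_j=0$ when $j$ exceeds the dimension. So for some $j\ge1$, $\|w_j\|$ is appreciable and $\|w_{j+1}\|$ is negligible. Put $w=w_j$. Up to a fixed normalizing constant,
$$|w\wedge\partial w|=|w_{j-1}|\,|w_{j+1}|,$$
as one sees by orthogonalizing $v,\partial v,\dots,\partial^jv$. Thus $w\wedge\partial w$ is negligible on every $X_K$. By Cauchy's estimates, $w$ is negligible on the disc $\frac12B$. We shall reach a contradiction by showing that $w$ is appreciable somewhere in every such disc.

\subsubsection{Good paths}
Call a path of bounded length in some $X_K$ \emph{good} if the minimum of $|w|$ on it is appreciable. The direction of $w$ moves with speed $O(|w\wedge dw|/|w|^2)$. So on a good path
\begin{equation}\label{line}
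w=f\,(e+\text{negligible}),
\end{equation}
where $e$ is a constant unit vector and $f=\langle w,e\rangle$. Let $\Delta$ be the increment of $\arg f$ along the path.

Let $\tilde f$ be another linear form in $w$, with constant moderate coefficients, which is appreciable on the path. By \eqref{line}, $\tilde f/f$ is an appreciable constant plus a negligible term. So the increment of $\arg\tilde f$ is $\Delta+o(1)$. In particular, up to $o(1)$, the quantity $\Delta$ is additive under subdivision and independent of the branch of $w$.

\begin{Lemma}\label{winding}
On a good, positively oriented circle $|\xi|=r$, some coordinate $g$ of $w^\flat$ is appreciable and has winding number $\Delta/2\pi+O(1)$.
\end{Lemma}

\begin{proof}
Comparing \eqref{line} at the two ends of the circle, we find a moderate number $\mu$ such that $Me-\mu e$ is negligible. Then $\det(M-\mu)$ is negligible, so we may replace $\mu$ by an eigenvalue of $M$. Let $\rho$ be the corresponding eigenvalue of $R$. On the contour used in Lemma \ref{frame}(i), $(\sigma-M)^{-1}e-(\sigma-\mu)^{-1}e$ is negligible. By Cauchy's formula,
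$$w^\flat=f\,\xi^{-\rho}(e+\text{negligible}).$$
Take the coordinate in which $e$ is largest. Its argument increases by $\Delta-2\pi\Re\rho+o(1)$, and $\Re\rho$ is bounded.
\end{proof}

We shall also use Jensen's formula: $\log|g|_r$ is a convex function of $\log r$, and its slope on a circle free of zeros is the winding number of $g$.

\subsubsection{The section $w$ is appreciable at some point of $X_0$}
Suppose not. By Lemma \ref{frame}(i) and the maximum principle, $w$ is appreciable at a point of the circle $|\xi|=r_{K_0}$ around some $p\in\Si$. Let $G_K$ be the functions associated to $w$ at $p$. By Lemma \ref{cartan}, $w$ is also appreciable at a point of the circle $|\xi|=2^{-d}r_{K_0}$. So the right side of \eqref{hadamard} is moderate. It follows that $\max|G_K|$ is appreciable for each fixed $K$.

By \eqref{hadamard} and Lemma \ref{cartan}, there are a coordinate $G$ of $G_K$ and a circle $|\tau|=\rho\in[\frac14,\frac12]$ on which
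$$|G|\ge e^{-C_1\Lambda}\max_{|\tau|\le1}|G_K|,$$
with $C_1$ \emph{independent of $K$}. Fix $K$ so large that the error in \eqref{GK} is at most $|G|/2$ on this circle. The circle is good, and on its arc in $\Sigma_l$ we have
$$|G-\tau^{m'}e^{-q}\xi^{-\alpha}f_l|\le|G|/2 .$$
Here $f_l$ is an appreciable linear form in $w$ with constant moderate coefficients, $q$ is a sum of some $q_i$, and $\alpha$ is the corresponding sum of the $\alpha_i$. Neither $q$ nor $\alpha$ depends on $l$.

The winding number of $G$ is nonnegative, $q$ is a single-valued function of $\tau$, and $\alpha$ is bounded. The circle covers $d$ times a circle $|\xi|=r$, with $r\asymp r_K$. Hence $\Delta\ge-C$ on the latter. By Lemma \ref{winding}, some coordinate $g$ of $w^\flat$ is appreciable there and has winding number at least $-C$. By convexity $|g|_1\ge r^C|g|_r$, which is appreciable. So $w$ is appreciable at a point of $|\xi|=1$, contrary to the assumption.

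\subsubsection{End of the proof of Proposition \ref{doubling}}
Apply Lemma \ref{cartan} to a suitable coordinate $f$ of $w$, on a fixed large domain in the universal covering of $X\setminus S$. It shows that $f$ is appreciable outside discs of arbitrarily small total radius. Choose circles $|\xi|=\rho_p\in[\frac12,1]$, $p\in S$. Choose also disjoint arcs of bounded length, with ends on these circles, which cut the exterior of the circles into a polygon. Each curve can be moved in a fixed family of parallel curves, so we may assume that the boundary of a lift of the polygon avoids the discs.

The increment of $\arg f$ along this boundary is nonnegative. The contributions of the two sides of each cut cancel up to $o(1)$, and the circles are traversed clockwise. Let $g_p$ be the coordinates given by Lemma \ref{winding} on these circles, and $\nu_p$ their winding numbers. We obtain
\begin{equation}\label{flux}
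\sum_{p\in S}\nu_p\le C .
\end{equation}

If $p\in\Sr$, then $\nu_p\ge-m'$. If $p\in\Si$, then $\log|g_p|_r$ is at least $-C\Lambda$ at $r=\rho_p$ and at most $C\Lambda$ at $r=r_{K_0}$. Put $\ell=\log(2+\Lambda)$, so that $\log(\rho_p/r_{K_0})\asymp\ell$. Convexity gives $\nu_p\ge-C\Lambda/\ell$. By \eqref{flux}, we then have $\nu_p\le C\Lambda/\ell$ for every $p$. Using convexity again,
$$\log|g_p|_r\ge\log|g_p|_{\rho_p}-\nu_p\log(\rho_p/r)\ge-C\Lambda\qquad(r_{K_0}\le r\le\rho_p).$$
So each of these circles contains a point where $|w|\ge e^{-C\Lambda}$, with $C$ independent of $r$. Every point of $X_K$ is thus at a bounded distance from such a point. By Lemma \ref{cartan}, $w$ is appreciable somewhere in $\frac12B$. This is the required contradiction. \hfill$\Box$

\subsection{Proof of the inequality $N\lesssim L+T$}\label{lower}

\subsubsection{The bound $t\lesssim\Lambda$}
Let $v_j=\psi\wedge\partial\psi\wedge\dots\wedge\partial^{j-1}\psi$, $1\le j\le n$. Let $B$ be a disc of small fixed radius in $X_0$. By Proposition \ref{doubling} and Lemma \ref{frame}(iii),
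\begin{equation}\label{local}
\sup_{2B}|v_j|\le e^{C\Lambda}\sup_B|v_j| .
\end{equation}
By Lemma \ref{cartan}(i), there is a point of $B$ at which $|v_j|\ge e^{-C\Lambda}\sup_{2B}|v_j|$ for all $j$. We can order the $\psi_i$ so that the Wronskians $W_j=W(\psi_1,\dots,\psi_j)$ satisfy $|W_j|\ge c|v_j|$ at this point. Indeed, every invertible matrix has nonzero leading minors after a permutation of its columns, and $c$ is uniform by compactness of the flag manifold. Hence Lemma \ref{cartan} applies to each $W_j$, with $\mathsf M=C\Lambda$.

The operator in \eqref{ode} has the Frobenius factorization
$$(\partial-g_n)\cdots(\partial-g_1),\qquad g_j=\partial\log(W_j/W_{j-1}),\quad W_0=1 .$$
So $a_j$ is a universal polynomial of weight $j$ in the $\partial^kg_i$, where $\partial^kg_i$ has weight $k+1$. By Lemma \ref{cartan}(ii), $|a_j|\lesssim\Lambda^j$ on half of the area of $B$. This set contains a point away from the special points, so $|a_j|_X\lesssim\Lambda^j$.

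Near $p\in\Si$ we repeat the argument with $\theta$ in place of $\partial$. This multiplies $v_j$ by a fixed power of $\xi$ times a unit, which does not affect \eqref{local}. We get
\begin{equation}\label{outer}
|b_j-\beta_jx^j|_r\lesssim\Lambda^j\quad\text{for }r^{-\kappa}\lesssim\Lambda .
\end{equation}

For smaller $r$, take $B$ centered on $|\xi|=r$, with $2B\subset\Sigma_0$. For $v=v_j$, the right side of \eqref{hadamard} is at most $e^{C\Lambda}$ by Proposition \ref{doubling}. Choose $K$ so that the center of $B$ lies on $|\tau|=\frac12$. Lemma \ref{cartan} applied to $G_K$, together with \eqref{GK}, gives \eqref{local} for $v_j^0$, uniformly in $r$. Now repeat the argument for the matrix $(e^{-q_i}\xi^{-\alpha_i}\theta^{j-1}\psi_i^0)$. After reordering the basis, on half of $B$ we have
$$\theta^k(g_i-\theta q_i-\alpha_i)=O(\Lambda^{k+1}),\qquad 0\le k\le n.$$
Since $|x|\ge\Lambda\ge T$ and $\delta\le1$, this gives
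$$g_i=-\kappa c_ix+O(\Lambda^\delta|x|^{1-\delta}),\qquad \theta^kg_i=O(\Lambda^\delta|x|^{k+1-\delta})\quad(k\ge1).$$
Therefore $|b_j-\beta_jx^j|_r\lesssim\Lambda^\delta r^{-\kappa(j-\delta)}$. With \eqref{outer}, this shows that \eqref{deft} holds for $t=C\Lambda$.

\subsubsection{The bound $\omega_J|J|\lesssim\Lambda$}
Since $\omega_J\lesssim t\lesssim\Lambda$, we may assume $|J|\ge6$. The annuli of \S\ref{necks} lie in $X_K$ for a fixed $K$. Let $J'$ be the middle third of $J$, and $\epsilon=e^{-|J|/3n}$. Let $Z$ be the matrix whose columns are the vectors $E_\epsilon^{-1}Y$ of the solutions $\psi_1,\dots,\psi_n$. By \eqref{frozen} and \eqref{shear}, along a radius,
$$dZ/ds=\big(B_J^0+O(t\epsilon)\big)Z\quad\text{on }J' .$$

Fixed powers of $t$, $|\xi|$ and $\epsilon$ lie between $e^{-C\Lambda}$ and $e^{C\Lambda}$. So, up to a factor $e^{C\Lambda}$, the norm $\|\bigwedge^jZ\|$ equals the largest of the norms of the sections $\partial^{i_1}\psi\wedge\dots\wedge\partial^{i_j}\psi$, $0\le i_1<\dots<i_j<n$. By Proposition \ref{doubling} and Lemma \ref{frame}(iii), its supremum over a small disc centered at $s\in J'$ is independent of $s$ up to a factor $e^{C\Lambda}$. By Gronwall's inequality, this supremum is within a factor $e^{Ct}$ of the value at the center.

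Thus each $\log\|\bigwedge^jZ\|$ varies by $O(\Lambda)$ on $J'$. Lemma \ref{QR} gives
$$\omega_J|J|\lesssim\Lambda+t\epsilon|J|\lesssim\Lambda .$$
By \eqref{Nsum}, $N\lesssim\Lambda$. This completes the proof of Theorem \ref{main}. \hfill$\Box$

\subsection{Proof of Theorem \ref{thP1}}\label{pfP1}

(iv) Equation \eqref{lax} is admissible, with $S=\Si=\{\infty\}$, $\xi=1/\lambda$, $\kappa=\frac52$, $d=2$, $\alpha_i=\frac14$ and $q_i=\pm(\frac45\lambda^{5/2}+z\lambda^{1/2})$. So $T=|z|^{5/4}$. The invariants $\mathbf f$ are polynomials in the $s_k$. Conversely, each $s_ks_{k+1}$ is an invariant, and determines $s_{k+3}$ by \eqref{surf}. Hence $L\asymp\log(2+\sum|s_k|)$.

Put $\rho=1+|z|^{1/2}+|V|^{1/3}$. By Theorem \ref{main} it suffices to show that $N+T\asymp\rho^{5/2}$. We have
$$b_1=1+\frac\lambda{\lambda-y},\qquad b_2+4\lambda^5=-\lambda^2(2z\lambda+U),\qquad U=2H-\frac{y'}{\lambda-y}.$$
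Consider only points with $|\lambda|\ge1$ and $|\lambda-y|\ge|\lambda|/2$; they fill more than half of each circle. At such points $|b_1|\le3$. Let $R\ge\max(|\lambda|,1+|z|^{1/2})$. If either $U$ or $V$ is $O(R^3)$, then $|H|\lesssim R^3+|y'|$. The definition of $H$ then gives $|y'|\lesssim(R+|y|)^{3/2}$, and so
\begin{equation}\label{UV}
|U-2V|=\frac{|y'|\,|1+\lambda\bar y|}{|\lambda-y|(1+|y|^2)}\lesssim\frac{(R+|y|)^{3/2}|\lambda|}{(|\lambda|+|y|)(1+|y|)}\lesssim R^{3/2}.
\end{equation}

Taking $R=\rho+|\lambda|$ we get $|b_2+4\lambda^5|\lesssim|\lambda|^2(\rho^3+\rho^2|\lambda|+|\lambda|^{3/2})$. This implies $t\lesssim\rho^{5/2}$, and $\omega_p(1/|\lambda|)\lesssim|\lambda|\rho^{3/2}$ for $|\lambda|\lesssim\rho$. Hence $N+T\lesssim\rho^{5/2}$. Conversely, take $R=|\lambda|=2(t+T)^{2/5}$. By \eqref{deft}, $U=O(R^3)$ at one of our points on this circle. By \eqref{UV}, $V=O(R^3)$, so $\rho^{5/2}\lesssim t+T$.

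\medskip
(i) Since $|V|\lesssim\|(z,y,y')\|^6$, part (iv) shows that $s_k\in\mathcal A$.

For the converse, we claim that every solution passes through a point with
\begin{equation}\label{point}
|z|<1,\qquad \|(z,y,y')\|^5\lesssim L .
\end{equation}
By (iv), $|V|\lesssim L^{6/5}$ for $|z|<1$. Suppose that $|y|\ge KL^{2/5}$ on this whole disc, poles being allowed. If $K$ is large, the definitions of $H$ and $V$ give $|y'^2/4y^3|\ge\frac12$. The function $u=y^{-1/2}$ is holomorphic in the disc, with $|u|\lesssim K^{-1/2}$ and $|u'|^2\ge\frac12$. For large $K$ this contradicts Cauchy's estimate. So $|y|\lesssim L^{2/5}$ at some point, and there $|y'|\lesssim L^{3/5}$. This proves \eqref{point}.

Solving \eqref{surf}, we see that the functions $s_{k+2},s_{k+3}$ give an isomorphism
\begin{equation}\label{chart}
\mathcal S\cap\{s_k\ne0\}\cong\{(a,b)\in\CC^2:\ 1+ab\neq0\},\qquad s_k=i(1+ab).
\end{equation}
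These five sets overlap and cover $\mathcal S$, which is therefore smooth and irreducible. For fixed $z$ the map $(y,y')\mapsto s$ is holomorphic and injective, hence biholomorphic onto an open subset of $\mathcal S$. These open sets cover $\mathcal S$ as $z$ varies. So every first integral is a holomorphic function on $\mathcal S$. If $F\in\mathcal A$, then $\log|F|\lesssim L$ by \eqref{point}, and $F$ is a polynomial by \cite{Bjork}.

\medskip
(ii) By (i) and \eqref{point}, $F$ is a polynomial which is $O((2+|s|)^\epsilon)$ on $\mathcal S$ for every $\epsilon>0$. So it has no poles at infinity on any algebraic curve in $\mathcal S$. It is therefore constant on every irreducible curve, and hence constant.

\medskip
(iii) The invertible regular functions on \eqref{chart} are $c(1+ab)^j$, with $c\neq0$ and $j\in\ZZ$. Such a function is regular on $\mathcal S$ exactly when $j\ge0$. \hfill$\Box$

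\section{Appendices}

\subsection{Two lemmas from function theory}\label{appA}

\begin{Lemma}\label{cartan}
Fix a connected Riemann surface $\Omega$ with a metric and a holomorphic vector field $\partial$, a compact set $\Omega'\subset\Omega$, and $\eta>0$. There is a constant $C$ with the following property. Let $f\not\equiv0$ be holomorphic on $\Omega$, with $\sup_\Omega|f|\le e^{\mathsf M}\sup_{\Omega'}|f|$ and $\mathsf M\ge1$. Then on $\Omega'$:

(i) $|f|\ge e^{-C\mathsf M}\sup_\Omega|f|$, outside finitely many discs of total radius at most $\eta$;

(ii) $|\partial^k(\partial f/f)|\le C\mathsf M^{k+1}$ for $0\le k\le n$, outside a set of area at most $\eta$.
\end{Lemma}

Part (i) also applies to vector functions, by taking the largest coordinate.

\begin{proof}
For concentric discs, (i) is Cartan's minimum modulus theorem \cite[Lecture 11]{Levin}. The general case follows along a finite chain of discs, and this also reduces (ii) to concentric discs with a coordinate $\lambda$. By Jensen's formula, $f$ has $O(\mathsf M)$ zeros $\lambda_i$ in an intermediate disc. Write $f=e^h\prod(\lambda-\lambda_i)$. By the Borel--Carath\'eodory inequality, the derivatives of $h$ are $O(\mathsf M)$ on the inner disc. The function $\sum|\lambda-\lambda_i|^{-1}$ has integral $O(\mathsf M)$, so it is $O(\mathsf M)$ outside a set of area $\eta$. Finally, $\sum|\lambda-\lambda_i|^{-k-1}\le(\sum|\lambda-\lambda_i|^{-1})^{k+1}$.
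\end{proof}

\begin{Lemma}\label{degree}
Let $a\not\equiv0$ be meromorphic on $X$, of bounded degree.

(i) $|a|\asymp|a|_X$ at a fixed positive distance in $X$ from the zeros and poles of $a$.

(ii) For $0<|\xi|\le2$, we have $|a(\xi)|\asymp|a|_{|\xi|}$ at a fixed positive distance from the zeros and poles in the metric $|d\xi/\xi|$. Also $|a|_r\asymp|a|_{r'}$ if $r\asymp r'$.

(iii) Suppose $a$ has no zeros or poles in $r_1<|\xi|<r_2\le1$. Then there are $b\in\CC$ and $k\in\ZZ$ such that $|a|_r=|b|r^k$ for $r_1\le r\le r_2$, and
$$a=b\,\xi^k\big(1+O(r_1/|\xi|+|\xi|/r_2)\big)\quad\text{for }2r_1\le|\xi|\le r_2/2 .$$
\end{Lemma}

\begin{proof}
The function $\log|a|-\log|a|_X$ is a signed sum of boundedly many Green functions of $X$. This proves (i). It also shows that $a=\mathrm{const}\cdot e^{h}\prod(\xi-\xi_i)^{\pm1}$, where the $\xi_i$ are the zeros and poles in $|\xi|<3$, and $h$ is holomorphic and uniformly bounded in $|\xi|\le2$, with $h(0)=0$. Parts (ii) and (iii) now follow factor by factor, since $|\xi-\xi_i|_r=\max(r,|\xi_i|)$.
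\end{proof}

\subsection{A lemma on almost diagonal systems}\label{appB}

\begin{Lemma}\label{QR}
Let $Z$ be an invertible $n\times n$ solution of $Z'=(B+E(s))Z$ on $[0,3h]$. Assume that $B$ is constant and diagonal, and that $E$ is continuous with $\|E\|\le\eta$. If each $\log\|\bigwedge^jZ\|$ varies by at most $\mathsf M\ge1$, then
$$h\,\|\Re B\|\lesssim\mathsf M+\eta h,$$
with a constant depending only on $n$.
\end{Lemma}

\begin{proof}
Multiply $Z$ on the right by a constant unitary matrix, so that its columns satisfy $|z_1\wedge\dots\wedge z_j|\ge c\|\bigwedge^jZ\|$ for all $j$ and for $s=0,h,2h,3h$. For small $c=c(n)$, a random unitary matrix does this with positive probability.

Let $\pi_j$ be the orthogonal projection on the span of $z_1,\dots,z_j$. Put $A=\Re B$ and $\sigma_j=\operatorname{tr}(\pi_jA)$, and let $u_j$ be the Hilbert--Schmidt norm of $\pi_j^\perp A\pi_j$. We have $\pi_j'=\pi_j^\perp(B+E)\pi_j+\pi_j(B+E)^*\pi_j^\perp$. Since $A$ commutes with $B$,
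\begin{equation}\label{flow}
(\log|z_1\wedge\dots\wedge z_j|)'=\sigma_j+O(\eta),\qquad \sigma_j'=2u_j^2+O(\eta u_j).
\end{equation}

Where $\sigma_j'\le0$ we have $u_j=O(\eta)$. There $A$ is within $O(\eta)$ of a Hermitian matrix commuting with $\pi_j$, so $\sigma_j$ is within $O(\eta)$ of a sum of $j$ eigenvalues of $A$. Such values form a set of measure $O(\eta)$, and $\sigma_j$ can decrease only through them. Hence $\sigma_j(s')\ge\sigma_j(s)-C\eta$ for $s'\ge s$.

Put $\gamma=\eta+\mathsf M/h$. By the first relation in \eqref{flow}, the means of $\sigma_j$ on $[0,h]$ and on $[2h,3h]$ are $O(\gamma)$. So $\sigma_j=O(\gamma)$ on $[h,2h]$. Integrating the second relation over $[h,2h]$, we find a point where $\sum_ju_j^2\lesssim\gamma/h+\eta^2\lesssim\gamma^2$. At that point, write $A$ in an orthonormal basis adapted to the $\pi_j$. Its diagonal entries are $\sigma_j-\sigma_{j-1}$, with $\sigma_0=0$, and its other entries are bounded by $\max u_j$. Thus $\|A\|\lesssim\gamma$.
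\end{proof}

\subsection{Further references}\label{refs}

The growth of Stokes multipliers of second order polynomial equations in a spectral parameter is studied in Sibuya's book \cite{Sibuya}. For \PI, expansions of the $s_k$ in several regimes of large initial or pole data are given in \cite{LJL}. Modified energies like $V$ are familiar from direct proofs of the Painlev\'e property \cite{GLS}.

The view of the Riemann--Hilbert map as a nonabelian exponential, and the study of its behavior at infinity, go back to Simpson \cite{Si90,Si91}; see also \cite{KNPS} for the relation with harmonic maps to buildings. In rank one, Theorem \ref{betti} is an elementary fact about exponentials of periods. Properness of the monodromy map of projective structures on a compact Riemann surface is proved in \cite{GKM}. Dumas \cite{Dumas} made it quantitative by means of surfaces in hyperbolic space, a tool specific to $n=2$. Moderate and negligible sequences have also been used in that setting \cite{CaoTan}.

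Several of our tools adapt classical ones. Bounding the coefficients of an equation by logarithmic derivatives of its solutions is the method of Wittich and Frei \cite{Laine}. The use of Wronskians and a residue count in Proposition \ref{doubling} is an approximate version of the multiplicity estimates of transcendence theory \cite{BB}. Lemma \ref{frame}(ii) is a small-norm form of the Malgrange--Sibuya theorem, and Lemma \ref{QR} uses Perron's triangularization.

\end{document}
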